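# The critical catenoid has least area among non-flat free boundary minimal surfaces in the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-flat free boundary minimal surface in the unit three-ball has area at least that of the critical catenoid, with equality only for the critical catenoid. We also show that the fourth min-max width of the ball equals this area, and we prove a sharp Willmore inequality for mean convex surfaces of positive genus. The proof attaches two four-parameter families to a surface of least area and compares their degrees.

## 1. Introduction

Let $B\subset\mathbb R^3$ be the open unit ball. A *free boundary minimal surface* (FBMS) is a compact connected immersed minimal surface in $\overline B$ whose boundary lies on $\partial B$ and which meets $\partial B$ orthogonally. It is *non-flat* if it does not lie in a plane.

Let $T>0$ solve $T\tanh T=1$. The *critical catenoid* is
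$$\mathbb K=\Big\{\tfrac1{T\cosh T}(\cosh t\cos\theta,\ \cosh t\sin\theta,\ t):|t|\le T\Big\},\qquad |\mathbb K|=\frac{2\pi}T\approx5.237 .$$

**Theorem A.** *Every non-flat free boundary minimal surface $\Sigma$ in $\overline B$ satisfies $|\Sigma|\ge|\mathbb K|$. Equality holds only if $\Sigma$ is congruent to $\mathbb K$.*

No assumption is made on topology, symmetry or embeddedness.

**Theorem B.** *The fourth Almgren–Pitts width of the ball is $\omega_4(\overline B)=|\mathbb K|$.*

**Theorem C.** *Let $S\subset\mathbb R^3$ be a closed connected embedded $C^{2,1}$ surface of positive genus. If its mean curvature $H$ (the sum of the principal curvatures) is nonnegative, then*
$$\frac14\int_SH^2\ \ge\ \frac{8\pi}T\approx20.95 .$$
*Equality holds for the union of $\mathbb K$ and its image under inversion in $\partial B$.*

### Previous results

Fraser and Schoen [FS1] proved that every FBMS has area at least $\pi$, the area of the equatorial disk; see also Brendle [Br]. McGrath and Zou [MZ] proved the sharp upper bound $4\pi$ for embedded surfaces of genus zero.

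In $\mathbb S^3$, Marques and Neves [MN] proved that the Clifford torus has the second smallest area among closed minimal surfaces. They also proved the Willmore conjecture, which is the bound $2\pi^2\approx19.74$ in Theorem C without mean convexity. Applied to the double of a non-flat FBMS under inversion, this gives the non-sharp bound $|\Sigma|\ge\pi^2/2\approx4.935$. The least-volume problem in higher-dimensional spheres is treated in the recent preprint [O], which we do not use.

Theorem A is the free boundary analogue of the Marques–Neves theorem. It answers Open Question 10 in Li's survey [Li]. Theorem B was conjectured by Chu [Ch]. Ko and Shao [KS] recently proved $\pi<\omega_4\le|\mathbb K|$ and recorded both problems as open. The uniqueness of $\mathbb K$ among embedded free boundary minimal annuli was proved by Parise and Zhu [PZ] and by Chodosh and Gianocca [CG]. That result gives Theorem A for annuli only.

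### Method

The argument of [MN] needs a canonical family with a sharp area bound, and it needs Urbano's classification of minimal surfaces of low index [U]. Neither has been available in the ball. In particular, it is not known whether $\mathbb K$ is the only FBMS of index four, and we do not prove this. Instead we construct two families, whose slices have area at most $|\Sigma|$ and whose boundary values are flat disks.

1. The *Lorentz family* (§3) exists for every embedded non-flat $\Sigma$ and has degree $\pm1$. It consists of the spacelike slices of a null hypersurface through $\Sigma$ in Minkowski space. It shows that a surface of least area has index four, and hence is star-shaped.

2. The *shadow family* (§4) exists for star-shaped $\Sigma$ and has degree $\pm(1-\chi(\Sigma))$. The double of $\Sigma$ bounds a mean convex solid, and the family consists of the shadows cast by this solid from a moving point.

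If $\Sigma$ has index four, the two families can be cut open at $\Sigma$ and glued together. Unless their degrees cancel, min-max theory then produces a non-flat FBMS of smaller area. A surface of least area is therefore an annulus.

The use of parallel surfaces and of a boundary degree follows Ros [R] and [MN]. The shadow estimate is inspired by the exterior cone monotonicity of Ekholm, White and Wienholtz [EWW] and by Volkmann's use of inversion [V]. That index four implies star-shapedness is due to Devyver [D] and Tran [Tr]; we include the short proof.

## 2. Preliminaries

### 2.1. Standard facts

On any surface with unit normal $n$, put
$$V_p=\frac{x-p}{|x-p|^2},\qquad \xi_p=V_p\cdot n .$$
The tangential divergence of $V_p$ is $2\xi_p^2$.

Let $\Sigma$ be an FBMS and $\Gamma=\partial\Sigma$. The outward conormal along $\Gamma$ is $\eta=x$. Hence $2|\Sigma|=|\Gamma|$ and $\int_\Gamma x=0$.

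Suppose $p\in\overline B$ has $k$ preimages in $\Sigma$. The field $V_p+V_{p/|p|^2}$ (or $V_0$, if $p=0$) has radial component $1$ on $\partial B$. The divergence theorem therefore gives $|\Sigma|\ge k\pi$, with strict inequality if $\Sigma$ is non-flat [V]. In particular, **an FBMS of area less than $2\pi$ is embedded.**

Now let $\Sigma$ be embedded and non-flat. It divides $\overline B$ into two closed regions $E^-$ and $E^+$. Let $N$ be the unit normal pointing into $E^+$, and let $\pm\kappa$ be the principal curvatures, with $\kappa\ge0$.

The surface is real-analytic up to the boundary [Le], so $\kappa>0$ almost everywhere. Consequently none of the functions $x\cdot e$, $N\cdot e$ (for $e\neq0$) and $(x-p)\cdot N$ vanishes identically.

The index form is
$$Q(f)=\int_\Sigma\big(|\nabla f|^2-2\kappa^2f^2\big)-\int_\Gamma f^2 .$$
We use two identities:
$$Q(t+v\cdot x)=-t^2|\Gamma|-2\int_\Sigma\kappa^2(t+v\cdot x)^2,\qquad Q(N\cdot e)=-2\int_\Sigma(N\cdot e)^2. \tag{2.1}$$
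The first follows by integration by parts. The second is [FS2, Theorem 3.1].

We also use the fact that **a free boundary minimal annulus of index four is congruent to $\mathbb K$** ([D, Corollary 7.3], [Tr, Corollary 3.11]).

### 2.2. Fillings and min-max

Let $\mathcal C$ be the space of subsets of $B$ of finite perimeter, with the $L^1$ metric. Write $P(E)$ for the perimeter of $E$ in the open ball. The quotient $\mathcal Z$ of $\mathcal C$ by complementation is the space of relative $2$-cycles mod $2$, with the flat topology and with mass $P$.

Let $\lambda\in H^1(\mathcal Z;\mathbb Z_2)$ be the class of the double cover $\mathcal C\to\mathcal Z$. A *$4$-sweepout* is a continuous map $\Psi$ from a finite complex to $\mathcal Z$, without concentration of mass, such that $\Psi^*\lambda^4\ne0$. The width $\omega_4$ is the infimum of $\sup P\circ\Psi$ over all $4$-sweepouts.

We use the following results of Li–Zhou [LZ] and Guang–Li–Wang–Zhou [GLWZ, Theorem 2.1 and §7]. The inequality in (a) is the discretization and interpolation theorem; see [LZ, Theorems 4.12 and 4.14] and [LMN, §2].

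**Min-max theorem.**

*(a) Let $\Psi$ be a continuous map from a finite complex to $\mathcal Z$ without concentration of mass. Let $\mathbf L$ be the infimum of the maximal mass over all $\mathbf F$-continuous maps homotopic to $\Psi$ in $\mathcal Z$. Then $\mathbf L\le\sup P\circ\Psi$. If $\mathbf L>0$, then $\mathbf L=\sum m_i|\Sigma_i|$ for finitely many embedded FBMS $\Sigma_i$ and positive integers $m_i$.*

*(b) The width $\omega_4$ is also such a sum.*

If such a sum lies in $(\pi,2\pi)$, then by §2.1 it is the area of a single non-flat FBMS.

By a *family* we mean a continuous map $\Phi$ from a compact space to $\mathcal C$ such that the perimeter of $\Phi(y)$ in any ball of radius $\varrho$ is at most $C\varrho^2$, uniformly in $y$. This bound excludes concentration of mass.

The bound holds for uniformly Lipschitz graphs. It also holds for the members of any globally subanalytic family of sets, by uniform finiteness [DM] and Crofton's formula. All sets constructed in §§3–4 belong to such families, so we will not check the bound again.

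For $\nu\in\mathbb S^2$ and $\vartheta\in\mathbb R$, let
$$D(\nu,\vartheta)=\{z\in B:\nu\cdot z+\vartheta>0\}.$$
This set is $B$ for $\vartheta\ge1$ and is empty for $\vartheta\le-1$. These sets form a $3$-sphere $\mathcal D\subset\mathcal C$, the suspension of $\mathbb S^2$. On $\mathcal D$, complementation is the antipodal map and $P\le\pi$.

**Definition.** A *filling* is a family $\Phi:M\to\mathcal C$, where $M$ is a compact oriented $4$-manifold and $\Phi(\partial M)\subset\mathcal D$. Its *degree* is the degree of $\Phi:\partial M\to\mathcal D$.

**Proposition 2.1.**

1. *We have $\omega_4>\pi$.*
2. *A filling of degree $\pm1$ defined on a $4$-ball satisfies $\sup P\circ\Phi\ge\omega_4$.*
3. *If a filling has nonzero degree and $\sup P\circ\Phi<2\pi$, then there is a non-flat FBMS of area at most $\sup P\circ\Phi$.*

*Proof.* Define
$$F(E)=\int_B(2\chi_E-1)\,(1,z)\,dz\in\mathbb R^4 .$$
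This map is continuous and is odd under complementation. By compactness, $P$ attains a minimum $P_0$ on $F^{-1}(0)$.

A set of half the volume of $B$ has $P\ge\pi$, with equality only for half-balls [BS]. Since $F\neq0$ on half-balls, $P_0>\pi$.

Over a $4$-sweepout, $F$ defines a section of a rank four bundle whose top Stiefel–Whitney class is $\Psi^*\lambda^4\neq0$. The section must vanish somewhere, so $\omega_4\ge P_0$. This proves (1).

Given a filling, attach $M$ to $\mathcal D/\pm=\mathbb{RP}^3$ by the boundary map. The resulting space $Y$ has the homotopy type of a finite complex. The map $\Phi$ and the inclusion of $\mathcal D/\pm$ define a map $\Psi:Y\to\mathcal Z$ with
$$\sup P\circ\Psi=\max(\pi,\ \sup P\circ\Phi).$$
In case (2), $Y\simeq\mathbb{RP}^4$ and $\Psi^*\lambda\neq0$. So $\Psi$ gives a $4$-sweepout, and (2) follows from (1).

For (3), let $\Psi'$ be homotopic to $\Psi$. Lift the homotopy to $\mathcal C$ over $M$ and over $\mathcal D$. This gives maps $\Phi':M\to\mathcal C$ and $j:\mathcal D\to\mathcal C$ such that $j$ commutes with complementation and $\Phi'=j\circ\Phi$ on $\partial M$.

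Suppose $F$ vanishes on neither image. Then $F\circ j:\mathcal D\to\mathbb R^4\setminus\{0\}$ is odd, so it has odd degree by Borsuk's theorem. Hence $F\circ\Phi'|_{\partial M}$ has nonzero degree. This is impossible, because it extends over $M$.

Thus $\mathbf L\ge P_0>\pi$, and the min-max theorem gives (3). ∎

We say that $\Phi$ is *below $a$ away from* a compact set $K\subset M$ if $P\circ\Phi\le a$ everywhere and $\sup P\circ\Phi<a$ outside every neighbourhood of $K$.

**Lemma 2.2.** *Let $a>\pi$, and let $\Phi$ be a filling that is below $a$ away from $K$. Suppose that for every $y\in K$ we have $P(\Phi(y))=a$ and the boundary of $\Phi(y)$ is not stationary in $B$. Then there is a filling of the same degree with $\sup P<a$.*

*Proof.* If $y_k\to y\in K$, then $P(\Phi(y_k))\to a$ by lower semicontinuity. By Reshetnyak's continuity theorem, the first variation of $P$ at $\Phi(y)$ along a fixed vector field is therefore continuous in $y$ at points of $K$.

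So we can cover $K$ by finitely many open sets $O_i$, disjoint from $\partial M$, and choose fields $Z_i\in C_c^\infty(B;\mathbb R^3)$ whose first variation is at most $-1$ for $y\in O_i$. Choose continuous functions $\chi_i\ge0$ supported in $O_i$, with $\sum\chi_i\ge1$ near $K$.

Flow $\Phi(y)$ along $\sum\chi_i(y)Z_i$ for time $\sigma$. The new perimeter is at most
$$P(\Phi(y))-\sigma\sum\chi_i(y)+C\sigma^2 .$$
For small $\sigma>0$ its supremum is less than $a$. ∎

### 2.3. Cutting a filling open

Let $\Sigma$ be an embedded FBMS. Extend $N$ to a smooth vector field tangent to $\partial B$. Its flow identifies a neighbourhood of $\Sigma$ in $\overline B$ with $\Sigma\times(-t_0,t_0)$.

For a small Lipschitz function $f$ on $\Sigma$, let $E_f$ be the region below its graph, so that $E_0=E^-$. Put $\mathcal A(f)=P(E_f)$. This is the integral of a smooth function of $(x,f,\nabla f)$. Writing $\|\cdot\|$ for the $W^{1,\infty}$ norm, we therefore have
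$$\mathcal A(f)=|\Sigma|+\tfrac12Q(f)+O(\|f\|^3),\qquad \mathcal A'(f)g=Q(f,g)+O(\|f\|^2\|g\|). \tag{2.2}$$

Let $\mathcal V$ be the span of the eigenfunctions of $Q$ with negative eigenvalue, and let $\Pi$ be the $L^2$ projection onto $\mathcal V$. The index of $\Sigma$ is $\dim\mathcal V$. Fix a small punctured ball $\mathcal V_*\subset\mathcal V\setminus\{0\}$ on which $\mathcal A<|\Sigma|$.

We say that a filling *passes through $\Sigma$* at an interior point of $M$ if, in coordinates $y\in\mathbb R^4$ centred at that point, $\Phi(y)=E_{f_y}$ with
$$\mathcal A(f_y)\le|\Sigma|,\qquad \|f_y\|=O(|y|),\qquad \sup_\Sigma|f_y-\Lambda y|=O(|y|^2). \tag{2.3}$$
Here $\Lambda:\mathbb R^4\to C^\infty(\Sigma)$ is linear, and $\Pi\Lambda$ is required to be injective.

**Lemma 2.3.** *In this situation, delete a sufficiently small ball $\{|y|<\varepsilon\}$ from $M$ and attach a collar $\{|y|=\varepsilon\}\times[0,2]$. Then $\Phi$ extends over the collar so that, for some $c>0$,*
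$$P(\Phi(y,\sigma))\le P(\Phi(y))-c\sigma .$$
*On the new boundary sphere, $\Phi(y,2)=E_{g(y)}$, where $g$ takes values in $\mathcal V_*$ and is homotopic there to $\Pi\Lambda$.*

*Proof.* For $f=f_y$ with $|y|=\varepsilon$, put $\Phi(y,\sigma)=E_{f^\sigma}$, where
$$f^\sigma=\begin{cases}f+\sigma\,\Pi f,&0\le\sigma\le1,\\ 2\Pi f+(2-\sigma)(f-\Pi f),&1\le\sigma\le2.\end{cases}$$

Since $\Pi f=\Pi\Lambda y+O(\varepsilon^2)$, we have $Q(\Pi f)\le-2c_1\varepsilon^2$ with $c_1>0$ independent of $\varepsilon$. For $\sigma\le1$, (2.2) gives
$$\frac d{d\sigma}\mathcal A(f^\sigma)=(1+\sigma)Q(\Pi f)+O(\varepsilon^3)\le-c_1\varepsilon^2 .$$

For $\sigma\ge1$ we have $Q(f^\sigma)\le Q(f^1)$, because $Q\ge0$ on $\ker\Pi$. Hence $\mathcal A(f^\sigma)\le\mathcal A(f^1)+O(\varepsilon^3)$. The estimate follows with $c=c_1\varepsilon^2/4$.

Finally, $g(y)=2\Pi f_y$ is joined to $\Pi\Lambda y$ by a segment in $\mathcal V_*$. ∎

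## 3. The Lorentz filling

**Proposition 3.1.** *Let $\Sigma$ be an embedded non-flat FBMS. There is a filling of degree $\pm1$, defined on a $4$-ball, that passes through $\Sigma$ at the centre and is below $|\Sigma|$ away from the centre.*

*Proof.* In Minkowski space, with metric $|dX|^2-d\tau^2$, consider the Lorentz invariant region
$$\Omega=\{(X,\tau)\in\mathbb R^3\times\mathbb R:\ |X|^2<1+\tau^2\}.$$
Let $\mathcal E$ be the set of points of $\Omega$ satisfying either

- $\tau\ge0$ and $\operatorname{dist}(X,E^-)\le\tau$, or
- $\tau<0$ and $\operatorname{dist}(X,E^+)>-\tau$.

**Step 1. Every point of $\Omega\cap\partial\mathcal E$ has the form $(x+\tau N(x),\tau)$, with $x\in\Sigma$ and $|\tau|\kappa(x)\le1$.**

This is clear if $\tau=0$. If $\tau>0$, then $\operatorname{dist}(X,E^-)=\tau$. Let $x\in E^-$ be a nearest point to $X$.

Suppose $|x|=1$. Then $-x$ lies in the tangent cone of $E^-$ at $x$; for $x\in\Gamma$ this follows from the free boundary condition. Hence $(X-x)\cdot x\ge0$, which gives $|X|^2\ge1+\tau^2$. This contradicts $(X,\tau)\in\Omega$.

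So $x$ is an interior point of $\Sigma$, and the ball $B_\tau(X)$ touches $\Sigma$ at $x$ from the side of $E^+$. This proves the claim for $\tau>0$. The case $\tau<0$ is symmetric.

**Step 2. There is $\tau_0$ such that $\Omega\cap\{\tau>\tau_0\}\subset\mathcal E\subset\{\tau\ge-\tau_0\}$.**

Since $\int_\Gamma x=0$ and $\Sigma$ is non-flat, every nonzero linear function changes sign on $\Gamma$. So there is $\delta\in(0,1)$ such that for each $X$, some $x\in\Sigma$ satisfies $x\cdot X\ge\delta|X|$.

If $(X,\tau)\in\Omega$ and $|\tau|>1/\delta$, then
$$|X-x|^2\le|X|^2-2\delta|X|+1\le\max\big\{1,\ \tau^2+2-2\delta\sqrt{1+\tau^2}\big\}<\tau^2 .$$
Since $x$ belongs to both $E^-$ and $E^+$, we may take $\tau_0=1/\delta$.

**Step 3. The family and its boundary values.**

For $v\in\mathbb R^3$, put $c=\sqrt{1+|v|^2}$ and let
$$L_v(X,\tau)=\Big(X+\frac{v\cdot X}{1+c}\,v+\tau v,\ \ v\cdot X+c\tau\Big)$$
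be the corresponding Lorentz boost. For $(v,t)\in\mathbb R^3\times\mathbb R$, define
$$\Phi(v,t)=\big\{z\in B:\ L_v(\sqrt{1+t^2}\,z,\ t)\in\mathcal E\big\}.$$

This is a rescaled slice of $\mathcal E$ by the hyperplane $c\tau-v\cdot X=t$. The null line $\tau\mapsto(x+\tau N,\tau)$ meets this hyperplane at
$$\tau(x)=\frac{t+v\cdot x}{c-v\cdot N(x)}.$$
Define $z:\Sigma\to\mathbb R^3$ by
$$L_v\big(\sqrt{1+t^2}\,z(x),\,t\big)=\big(x+\tau(x)N(x),\ \tau(x)\big).$$
By Step 1,
$$B\cap\partial\Phi(v,t)\subset z\big(\{x\in\Sigma:|\tau(x)|\kappa(x)\le1\}\big). \tag{3.1}$$
This set has zero volume, so $\Phi$ is continuous in $L^1$.

Now use the parameters $u=v/c\in B$ and $\vartheta=t/\sqrt{1+t^2}\in(-1,1)$. The time coordinate of $L_v(\sqrt{1+t^2}\,z,t)$ is
$$c\sqrt{1+t^2}\,(u\cdot z+\vartheta).$$
The factor $c\sqrt{1+t^2}$ tends to infinity at the boundary of $\overline B\times[-1,1]$. By Step 2, $\Phi$ extends continuously to this boundary, with values $\{z\in B:u\cdot z+\vartheta>0\}$.

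On $\mathbb S^2\times[-1,1]$ this is the defining parametrization of $\mathcal D$. The two remaining faces map to $B$ and $\emptyset$. So $\Phi$ is a filling of degree $\pm1$.

**Step 4. The area bound.**

The differential of $(x+\tau N,\tau)$ is $(dx+\tau\,dN,0)+(N,1)\,d\tau$. The vector $(N,1)$ is null and is orthogonal to the first term. Therefore
$$(1+t^2)|dz|^2=|dx+\tau\,dN|^2,$$
and $z$ has Jacobian $|1-\tau^2\kappa^2|/(1+t^2)$. By (3.1) and the inequality $0<c-v\cdot N<2c$,
$$P(\Phi(v,t))\le\frac1{1+t^2}\int_\Sigma\Big(1-\frac{\kappa^2(t+v\cdot x)^2}{4c^2}\Big)_+\le|\Sigma| .$$

Suppose the middle expression tends to $|\Sigma|$ along a sequence. Then $t\to0$. Moreover, every limit $u$ of $v/c$ satisfies $\kappa\,u\cdot x\equiv0$, so $u=0$ and $v\to0$. On the boundary of the parameter space, $P\le\pi<|\Sigma|$. Thus $\Phi$ is below $|\Sigma|$ away from the centre.

**Step 5. The centre.**

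For small $(v,t)$, the map $z$ is a smooth perturbation of the inclusion:
$$z(x)=x+(t+v\cdot x)N+O(|v|^2+t^2).$$
It sends $\Gamma$ into $\partial B$, because $|x+\tau N|^2-\tau^2=1$ on $\Gamma$. So $z(\Sigma)$ is the graph of a smooth function $f$. By (3.1) and continuity, $\Phi(v,t)=E_f$.

Thus (2.3) holds with $\Lambda(v,t)=t+v\cdot x$. By (2.1), $Q\circ\Lambda$ is negative definite, so $\Pi\Lambda$ is injective. ∎

From now on, write $a=\omega_4(\overline B)$.

**Corollary 3.2.** *We have $\pi<a\le|\mathbb K|<2\pi$. The least area of a non-flat FBMS is attained and equals $a$. Every filling of nonzero degree satisfies $\sup P\circ\Phi\ge a$.*

*Proof.* Propositions 3.1 and 2.1 give $\pi<a\le|\Sigma|$ for every embedded non-flat $\Sigma$, including $\mathbb K$. A non-embedded FBMS has area at least $2\pi$. By part (b) of the min-max theorem, $a$ is the area of a non-flat FBMS. The last assertion now follows from Proposition 2.1(3). ∎

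## 4. The shadow filling

In this section $U\subset\mathbb R^3$ is a compact subanalytic domain whose boundary $S$ is a connected $C^2$ surface of genus $\gamma$. Let $n$ be the **inward** unit normal. Let $H=-\operatorname{div}_Sn$, so that round balls have $H>0$.

Write $\widehat{\mathbb R}^3=\mathbb R^3\cup\{\infty\}$, and put
$$H_p=H+4\xi_p\quad(p\in\mathbb R^3),\qquad H_\infty=H .$$
If a Möbius transformation sends $p$ to $\infty$, the density $H^2dA$ of the image surface pulls back to $H_p^2\,dA$. This is the formula for mean curvature under the conformal factor $|x-p|^{-2}$. Consequently $H_p^2\,dA$ is Möbius invariant, provided $p$ is moved together with $S$.

Since $H_p^2-H^2=8(2\xi_p^2+H\xi_p)=8\operatorname{div}_SV_p^\top$, we have
$$w:=\frac1{16}\int_SH^2=\frac1{16}\int_SH_p^2\qquad(p\notin S). \tag{4.1}$$
Define
$$m(p,q)=\frac1{16}\int_S\min(H_p^2,H_q^2).$$
By Fatou's lemma, $m$ is lower semicontinuous on $\widehat{\mathbb R}^3\times\widehat{\mathbb R}^3$, and $0\le m\le w$.

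### 4.1. The area of a shadow

For $p\notin\operatorname{int}U$ and $\omega\in\mathbb S^2$, let
$$\rho_p(\omega)=\inf\{t>0:p+t\omega\in U\}\in[0,\infty].$$
For $0<r\le\infty$, define
$$G_U(p,r)=\{z\in B\setminus\{0\}:\ \rho_p(z/|z|)<r|z|\},\qquad G_U(\infty,r)=\emptyset .$$
For finite $r$, this is the part of $B_r(p)$ that a light at $p$ does not reach, rescaled to the unit ball. For $r=\infty$ it is a cone.

The set $G_U(p,r)$ depends continuously on $(p,r)$, also when $U$ moves continuously through compact Möbius images. Indeed, by Sard's theorem almost every ray from $p$ is transverse to $S$, including at its initial point if $p\in S$. For such a ray, the hitting distance is continuous under these perturbations, and the property $\rho_p(\omega)=\infty$ is stable. As $p\to\infty$, the solid angle subtended by $U$ tends to zero.

**Lemma 4.1.** *Let $p\in\mathbb R^3\setminus U$. If either $H\ge0$ or $r=\infty$, then*
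$$P(G_U(p,r))\le\frac1{16}\int_{S\cap B_r(p)}(H_p^2-H^2)_+ . \tag{4.2}$$

*Proof.* Translate so that $p=0$, and write $\rho=\rho_0$ and $\xi=\xi_0$. By subanalytic stratification [DM], we can divide $\mathbb S^2$ into finitely many points, smooth arcs and open cells with the following properties:

- on each cell, $\rho$ is either identically $\infty$ or finite and of class $C^2$;
- from each cell where $\rho$ is finite, $\rho$ extends continuously to the adjacent arcs, with $C^1$ boundary values.

Consider a cell where $\rho$ is finite. The radial graph of $\rho$ is a piece of $S$ through which the rays enter $U$. Put
$$W=\sqrt{\rho^2+|\nabla\rho|^2},\qquad \zeta=\frac{\nabla\rho}{W}.$$
Then
$$n=\frac\rho W\,\omega-\zeta,\qquad \xi=\frac1W,\qquad dA=\rho W\,d\omega,\qquad \operatorname{div}_{\mathbb S^2}\zeta=\frac{2\rho}W+\rho H .$$

Let $\varphi=(1-\rho^2/r^2)_+$ where $\rho<\infty$, and $\varphi=0$ elsewhere. On $\{\rho<r\}$, the formulas above give
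$$\operatorname{div}_{\mathbb S^2}(\varphi\zeta)\,d\omega=\Big(2\xi^2+\varphi H\xi-\frac2{r^2}\Big)dA. \tag{4.3}$$

The field $\zeta$ is determined by the normal to $S$ at $\rho(\omega)\omega$. So $\varphi\zeta$ has matching boundary values along every arc across which $\rho$ does not jump.

Let $J$ be the union of the remaining arcs. Along $J$, denote the one-sided limits by $\rho_-<\rho_+\le\infty$, and let $\nu$ be the unit conormal pointing to the $+$ side. We claim that
$$\zeta_-=\nu .$$

Let $x=\rho_-\omega\in S$. If the ray were transverse to $S$ at $x$, then all nearby rays would meet $S$ near $x$, forcing $\rho_+\le\rho_-$. So $n(x)\perp\omega$. The normal is also perpendicular to the curve $\rho_-(\omega)\omega$, $\omega\in J$, so $n(x)=\pm\nu$.

If $n(x)=\nu$, then $x+\epsilon\nu\in U$ for small $\epsilon>0$, which again forces $\rho_+\le\rho_-$. Hence $n(x)=-\nu$, and the claim follows.

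Let $S'$ be the graph of $\rho$ over the part of the cells where $\rho<r$. The boundary of $G_U(0,r)$ consists of $S'/r$ and radial walls over $J$. Thus
$$P(G_U(0,r))=\frac{|S'|}{r^2}+\frac12\int_J(\varphi_--\varphi_+).$$

Integrate (4.3) over the cells, and use $\zeta_-=\nu$ and $|\zeta_+|\le1$. This gives
$$\int_J(\varphi_--\varphi_+)\le\int_J(\varphi_-\zeta_--\varphi_+\zeta_+)\cdot\nu=\int_{S'}(2\xi^2+\varphi H\xi)-\frac{2|S'|}{r^2}.$$

Under either hypothesis, $\varphi H\xi\le H\xi$ on $S'$. Therefore
$$P(G_U(0,r))\le\frac12\int_{S'}(2\xi^2+H\xi)=\frac1{16}\int_{S'}(H_0^2-H^2).\qquad∎$$

Combining (4.1) and (4.2), under the same hypotheses we get
$$P(G_U(p,r))\le w-m(p,\infty). \tag{4.4}$$
By lower semicontinuity of $P$ and $m$, this also holds for $p\in S$ and for $p=\infty$.

To close up the family we need one elementary fact.

**Lemma 4.2.** *Let $E\in\mathcal C$. Suppose the trace of $E$ covers the hemisphere $\{z\in\partial B:z\cdot\nu>0\}$, except for a set of area $\epsilon$. Then for every $\vartheta$,*
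$$P(E\cup D(\nu,\vartheta))\le P(E)+\epsilon .$$
*If instead $E\subset D(\nu,0)$, then $P(E\cap D(\nu,\vartheta))\le P(E)$ for every $\vartheta$.*

*Proof.* Apply the divergence theorem to the constant field $\nu$ on $D(\nu,\vartheta)\setminus E$. It shows that the flat face of this set has area at most $\epsilon$ plus the perimeter of $E$ inside $D(\nu,\vartheta)$. This proves the first assertion for almost every $\vartheta$, and lower semicontinuity gives it for all $\vartheta$. The second assertion follows by taking complements. ∎

### 4.2. Construction of the filling

Assume now that $H\ge0$, and fix a small $\delta>0$.

Let $R=\max_U|x|$, attained at $q_*\in S$. Let $\mu_s$, $s\ge0$, be the conformal dilations of $B_R$ with repelling fixed point $q_*$ and attracting fixed point $-q_*$. Put
$$U_s=\mu_s(U)\subset\overline B_R,\qquad q_s=\mu_s^{-1}(\infty).$$
As $s$ increases, $q_s$ moves from $\infty$ towards $q_*$ along the ray $\{tq_*:t>1\}$.

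The domain $U$ contains a ball tangent to $\partial B_R$ at $q_*$. We can therefore choose $s_1$ so large that
$$B_{(1-\delta)R}\subset U_{s_1},\qquad |q_{s_1}|\le2R .$$

Let $d$ be the signed distance to $\partial U_s$, positive inside, and let $\bar p$ be the nearest point of $\partial U_s$ to $p$. Choose $d_0\in(0,\delta R)$ so small that $\{|d|<3d_0\}$ is a tubular neighbourhood for all $s\le s_1$.

Extend $G=G_{U_s}$ to points $p\in U_s$ by
$$G(p,r)=\begin{cases}G(\bar p,r)\cup D\Big(n(\bar p),\ \dfrac{d(p)}{\min(r,d_0)}\Big),&0\le d(p)\le d_0,\\[2mm] B,&d(p)\ge d_0.\end{cases}$$
We have $G(\bar p,r)\supset D(n(\bar p),0)$. So the extension is continuous, and in the first case Lemma 4.2 gives $P(G(p,r))\le P(G(\bar p,r))$.

The filling is defined on $\widehat{\mathbb R}^3\times[0,1]$ by concatenating three homotopies.

**Stage 1: vary the scale.** Use $G_U(\psi_r(p),r)$ for $0<r\le\infty$, where $\psi_r$ is the following homeomorphism. It is the identity if $r\ge d_0$, and it always fixes $\{|d|\ge2d_0\}$. For $r<d_0$ it moves points along the normals to $S$, changing $d$ by the odd piecewise linear map with $0\mapsto0$, $d_0\mapsto r$ and $2d_0\mapsto2d_0$.

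Blowing up $S$ gives its tangent planes. So this family extends continuously to $r=0$, with values
$$g_S(p)=D\big(n(\bar p),\,d(p)/d_0\big)\quad\text{for }|d(p)|\le d_0 ,$$
and with value $B$ or $\emptyset$ when $d(p)\ge d_0$ or $d(p)\le-d_0$, respectively.

Over the complement of the two poles of $\mathcal D$, the map $g_S$ is the Gauss map times a homeomorphism of intervals. Orient $\mathcal D$ so that $g_S$ has degree one when $S$ is a round sphere. By Gauss–Bonnet, in general
$$\deg g_S=1-\gamma .$$

**Stage 2: make the solid nearly round.** Use $G_{U_s}(p,\infty)$ for $0\le s\le s_1$.

In Stage 1, where we set $s=0$, estimate (4.4) applies because $H\ge0$. In Stage 2 it applies because $r=\infty$. By Möbius invariance, every set in these two stages satisfies
$$P\le w-m(p',q_s), \tag{4.5}$$
where either $p'=\mu_s^{-1}(p)$, or $p'$ is some point within distance $2d_0$ of $S$.

**Stage 3: straighten the cones.** Write $G(p)=G_{U_{s_1}}(p,\infty)$ and $\nu=-p/|p|$. Let $\beta(p)\in[-1,1]$ be a continuous function of $|p|$, equal to $1$ for $|p|\le R$ and to $-1$ for $|p|\ge(1+\delta)R$.

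First use
$$G(p)\cup D(\nu,\vartheta),\qquad\text{with $\vartheta$ increasing linearly from $-1$ to $\beta(p)$.}$$
This is well defined near $p=0$, where $G(p)=B$. At the end of this step the value is $B$ for all $|p|\le R$, and we keep it so.

For $|p|\ge R$, define $\theta\in[0,\pi/2)$ by $\sin\theta=(1-\delta)R/|p|$. Since $B_{(1-\delta)R}\subset U_{s_1}\subset\overline B_R$,
$$\{z\in B:z\cdot\nu>|z|\cos\theta\}\subset G(p)\subset D(\nu,0).$$
For these $p$, next use
$$\big(G(p)\cap D(\nu,\alpha)\big)\cup D(\nu,\beta(p)),\qquad\text{with $\alpha$ decreasing linearly from $0$ to $-\cos\theta$.}$$

The final value is $D(\nu,\max(\beta,-\cos\theta))$. Its second argument depends only on $|p|$, and runs from $1$ at $|p|=R$ to $-1$ at infinity. So the final map $\widehat{\mathbb R}^3\to\mathcal D$ is homotopic to $g_{\partial B_R}$ and has degree one.

We estimate the perimeter in this stage using Lemma 4.2. The intersections do not increase perimeter. The unions have no effect unless $|p|\le(1+\delta)R$. In that case the set being enlarged contains a round cone about $\nu$ of half-angle $\pi/2-o(1)$, uniformly as $\delta\to0$. (For $p\in U_{s_1}$, either $G(p)=B$ or we use $|p-\bar p|\le\delta R$.) Hence, throughout Stage 3,
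$$P\le w-m_*+o(1),\qquad m_*=\min\{m(p,tq_*):p\in\widehat{\mathbb R}^3,\ 1\le t\le2\}. \tag{4.6}$$

The two ends of the cylinder have degrees $1-\gamma$ and $1$. We have proved the following.

**Proposition 4.3.** *If $H\ge0$, the construction above gives a filling of degree $\pm\gamma$ satisfying (4.5) and (4.6).* ∎

Letting $\delta\to0$ and applying Corollary 3.2, we obtain
$$\frac1{16}\int_SH^2\ge a\qquad\text{whenever }H\ge0\text{ and }\gamma\ge1. \tag{4.7}$$

## 5. The surface of least area

Let $\Sigma$ be **any** non-flat FBMS of area $a$. Such a surface exists by Corollary 3.2, and it is embedded because $a<2\pi$. We show that it is congruent to $\mathbb K$.

### Step 1. The index is four

By Proposition 3.1, $\dim\mathcal V\ge4$. Suppose $\dim\mathcal V\ge5$.

Cut the Lorentz filling open using Lemma 2.3. Since $\pi_3(\mathcal V_*)=0$, the new boundary sphere can be capped by a $4$-ball mapped into $\mathcal V_*$. The result is a filling of degree $\pm1$ with $\sup P<a$. This contradicts Corollary 3.2, so $\dim\mathcal V=4$.

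### Step 2. The surface is star-shaped

The function $h=x\cdot N$ is a nonzero Jacobi field vanishing on $\Gamma$. By unique continuation, $\partial_\eta h\not\equiv0$, so $h$ is not in the nullspace of $Q$.

A function vanishing on $\Gamma$ is $Q$-orthogonal to every Jacobi field. Together with (2.1), this gives
$$Q(th+N\cdot e)=-2\int_\Sigma(N\cdot e)^2 .$$
A function $f$ with $\Pi f=0$ and $Q(f)\le0$ lies in the nullspace of $Q$. It follows that
$$(e,t)\longmapsto\Pi(th+N\cdot e)\quad\text{is injective.} \tag{5.1}$$

If $h$ changed sign, the first Dirichlet eigenfunction $\phi$ of the Jacobi operator would satisfy $Q(\phi)<0$. It is $Q$-orthogonal to $h$ and to each $N\cdot e$. The same argument would then make $\Pi$ injective on a five-dimensional space, contrary to Step 1.

So we may choose $N$ with $h\ge0$. By the strong maximum principle and Hopf's lemma,
$$h>0\ \text{ on }\Sigma\setminus\Gamma,\qquad \partial_\eta h<0\ \text{ on }\Gamma. \tag{5.2}$$
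By minimality, $\partial_\eta h=\eta\cdot D_\eta N$ equals the geodesic curvature of $\Gamma$ in $\partial B$, up to sign. In particular, the cone over $\Gamma$ is not minimal.

### Step 3. The double is mean convex

By (5.2), $0\notin\Sigma$, and a radius of $B$ can cross $\Sigma\cap B$ only transversally, from $E^-$ into $E^+$. So each radius crosses at most once, and $0\in E^-$. A radius ending on $\Gamma$ does not meet $\Sigma\cap B$, since otherwise all nearby radii would end in $E^+$.

Let $\iota(x)=x/|x|^2$, and put
$$U=E^+\cup\iota(E^+),\qquad S=\partial U=\Sigma\cup\iota(\Sigma).$$
Along $\Gamma$ the two halves have the same tangent planes. They also have the same second fundamental forms there, because $\Gamma$ is a line of curvature and $h=0$ on $\Gamma$. So $S$ is subanalytic and of class $C^{2,1}$. Its genus is
$$\gamma=1-\chi(\Sigma).$$

On $\Sigma$ we have $n=N$ and $H=0$. On $\iota(\Sigma)$ we have $H_0=0$, because its inverse is minimal. We also have $\xi_0\le0$ there, because rays from $0$ leave $U$ through $\iota(\Sigma)$. Thus $H=-4\xi_0\ge0$ on $\iota(\Sigma)$, and $U$ is mean convex.

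By (4.1) and the divergence theorem for $V_0$ on $\Sigma$,
$$w=\frac1{16}\int_SH_0^2=\int_\Sigma\xi_0^2=\frac12|\Gamma|=|\Sigma|=a. \tag{5.3}$$

We also claim that
$$m(p,q)=0\quad\Longrightarrow\quad\{p,q\}=\{0,\infty\}. \tag{5.4}$$
If $m(p,q)=0$, then by analyticity one of $H_p,H_q$ vanishes identically on $\Sigma$. For finite $p$ we have $H_p=4\xi_p\not\equiv0$ on $\Sigma$. So one of the two points is $\infty$. Applying the same argument to $\iota(\Sigma)$, using Möbius invariance, shows that one of them is $0$.

### Step 4. The largest shadows

Take the filling of Proposition 4.3 for this $U$, with $2d_0<\operatorname{dist}(0,S)$. By (5.4), $m_*>0$. We may therefore fix $\delta$ so that $P\le a-m_*/2$ throughout Stage 3.

In Stages 1 and 2 we have $P\le a$. By (4.5), (5.4) and lower semicontinuity of $m$, the perimeter can approach $a$ only near the arc $\{p=0\}$ of Stage 1.

The right side of (4.2) is continuous in $(p,r)$ for $p$ near $0$. At $p=0$ and $r<1$, it equals $\int_{\Sigma\cap B_r}\xi_0^2$, which is less than $a$. Hence the filling is below $a$ away from
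$$K=\{p=0,\ 1\le r\le\infty\}.$$

For $r\ge1$, the boundary of $G_U(0,r)$ in $B$ is
$$r^{-1}\Sigma\ \cup\ \{tx:x\in\Gamma,\ r^{-1}\le t<1\}.$$
Its area is $r^{-2}|\Sigma|+\frac12(1-r^{-2})|\Gamma|=a$. By Step 2, it is not stationary when $1<r\le\infty$.

### Step 5. The complements of the shadows pass through $\Sigma$

We verify (2.3) for $B\setminus G_U(p,r)$ at $(p,r)=(0,1)$. Put $\epsilon=|p|+|1-r|$.

A ray from $0$ through a point of $\Gamma$ meets $U$ only at that point. By (5.2), the signed distance to $S$ is strictly concave along the ray near that point. Every other ray from $0$ either misses $U$ or crosses $S$ transversally exactly twice. By compactness, for small $p$ each ray from $p$ misses $U$, touches it at a single point, or crosses $S$ transversally exactly twice.

It follows that the boundary of the unlit region consists of
$$S_p=\{x\in S:(x-p)\cdot n\ge0\}$$
and the tangent half-lines issuing from $\partial S_p$ away from $p$.

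By (5.2) and the implicit function theorem, $\partial S_p$ is $C^1$-close to $\Gamma$ and lies within $O(|p|)$ of it. The tangent plane is constant along each half-line, so the whole boundary is a $C^1$ surface. Only a length $O(\epsilon)$ of each half-line lies in $B_r(p)$.

Since $S$ is $C^2$, for each point $x'$ of this boundary in $B_r(p)$ there is $x\in\Sigma$ with
$$x'-x=O(\epsilon),\qquad (x'-x)\cdot N(x)=O(\epsilon^2),$$
and the normal at $x'$ is $N(x)+O(\epsilon)$.

Now rescale by $x'\mapsto(x'-p)/r$. The rescaled surface crosses the flow lines of §2.3 transversally, always in the same direction, so it is a graph over $\Sigma$. Thus $B\setminus G_U(p,r)=E_f$, where
$$\|f\|=O(\epsilon),\qquad f=(1-r)h-p\cdot N+O(\epsilon^2)\quad\text{uniformly on }\Sigma .$$
By (5.1) and Step 4, the complemented filling passes through $\Sigma$. Its degree is still $\pm\gamma$.

### Step 6. Comparison of the degrees

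Use Lemma 2.3 to cut open both the Lorentz filling and the complemented shadow filling at $\Sigma$. Since $\dim\mathcal V=4$, each new boundary sphere maps to $\mathcal V_*\simeq\mathbb S^3$ with degree $\pm1$.

Identify the two spheres so that these maps are homotopic, and join them by a cylinder mapped into $\mathcal V_*$. This gives a filling on the connected sum of the two parameter spaces. Its degree is
$$\pm1\pm\gamma .$$

On the joining cylinder, $\sup P<a$. By Proposition 3.1, Step 4 and the collar estimate in Lemma 2.3, the new filling is below $a$ away from the arc
$$\{p=0,\ 1+\varepsilon\le r\le\infty\}.$$
Every slice on this arc has perimeter $a$ and is not stationary. Lemma 2.2 therefore gives a filling of degree $\pm1\pm\gamma$ with $\sup P<a$.

By Corollary 3.2 this degree must be zero. Hence $\gamma=1$, so $\chi(\Sigma)=0$. Being embedded in the ball, $\Sigma$ is orientable, and so it is an annulus. It has index four, so it is congruent to $\mathbb K$ by §2.1.

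### Proofs of Theorems A, B and C

By Corollary 3.2, $\omega_4(\overline B)$ is the least area of a non-flat FBMS. We have shown that every non-flat FBMS with this area is congruent to $\mathbb K$. This proves Theorems A and B.

Let $S$ be as in Theorem C. Running mean curvature flow for a short time gives embedded real-analytic mean convex surfaces of the same genus, which converge to $S$ in $C^2$. Apply (4.7) to these surfaces and pass to the limit. This gives
$$\frac14\int_SH^2\ge4a=\frac{8\pi}T .$$
By Step 3, the double of $\mathbb K$ is a mean convex $C^{2,1}$ torus. By (5.3), it attains equality. ∎

## References

[BS] J. Bokowski and E. Sperner Jr., *Zerlegung konvexer Körper durch minimale Trennflächen*, J. Reine Angew. Math. 311/312 (1979).

[Br] S. Brendle, *A sharp bound for the area of minimal surfaces in the unit ball*, Geom. Funct. Anal. 22 (2012).

[CG] O. Chodosh and M. Gianocca, preprint (2026), as described in [PZ, §1].

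[Ch] A. C.-P. Chu, *A free boundary minimal surface via a 6-sweepout*, J. Geom. Anal. 33 (2023).

[D] B. Devyver, *Index of the critical catenoid*, Geom. Dedicata 199 (2019).

[DM] L. van den Dries and C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[EWW] T. Ekholm, B. White and D. Wienholtz, *Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$*, Ann. of Math. 155 (2002).

[FS1] A. Fraser and R. Schoen, *The first Steklov eigenvalue, conformal geometry, and minimal surfaces*, Adv. Math. 226 (2011).

[FS2] A. Fraser and R. Schoen, *Sharp eigenvalue bounds and minimal surfaces in the ball*, Invent. Math. 203 (2016).

[GLWZ] Q. Guang, M. Li, Z. Wang and X. Zhou, *Min-max theory for free boundary minimal hypersurfaces II: general Morse index bounds and applications*, Math. Ann. 379 (2021); arXiv:1907.12064.

[KS] D. Ko and G. Shao, *Free boundary minimal annuli in convex balls*, arXiv:2608.14679.

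[Le] H. Lewy, *On minimal surfaces with partially free boundary*, Comm. Pure Appl. Math. 4 (1951).

[Li] M. Li, *Free boundary minimal surfaces in the unit ball: recent advances and open questions*, arXiv:1907.05053.

[LZ] M. Li and X. Zhou, *Min-max theory for free boundary minimal hypersurfaces I: regularity theory*, J. Differential Geom. 118 (2021).

[LMN] Y. Liokumovich, F. C. Marques and A. Neves, *Weyl law for the volume spectrum*, Ann. of Math. 187 (2018).

[MN] F. C. Marques and A. Neves, *Min-max theory and the Willmore conjecture*, Ann. of Math. 179 (2014).

[MZ] P. McGrath and J. Zou, *On the areas of genus zero free boundary minimal surfaces embedded in the unit 3-ball*, arXiv:2301.01892.

[O] OpenAI, *The Solomon–Yau least-volume theorem*, preprint (2026), github.com/openai/math.

[PZ] D. Parise and J. J. Zhu, *Uniqueness of free boundary minimal annuli*, arXiv:2609.17512.

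[R] A. Ros, *The Willmore conjecture in the real projective space*, Math. Res. Lett. 6 (1999).

[Tr] H. Tran, *Index characterization for free boundary minimal surfaces*, Comm. Anal. Geom. 28 (2020).

[U] F. Urbano, *Minimal surfaces with low index in the three-dimensional sphere*, Proc. Amer. Math. Soc. 108 (1990).

[V] A. Volkmann, *A monotonicity formula for free boundary surfaces with respect to the unit ball*, Comm. Anal. Geom. 24 (2016).
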